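# Trickle-down at Self-Consistent Profiles: A Sharp Dobrushin Condition and the Potts Model near Uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dobrushin's condition, and its spectral form due to Leake and Oveis Gharan, bound the influence between two sites under the worst pinning of all other sites. For most multi-state systems this misses the phase transition by a constant factor. We show that when each single interaction is weak, it suffices to bound the largest eigenvalue of the influence matrix at profiles that approximately solve the mean-field equations. The condition makes no assumption on the graph, and it is sharp: it determines the worst-case spectral gap of the Glauber dynamics in the large-degree limit.

As an application, the Glauber dynamics for the antiferromagnetic $q$-state Potts model mixes rapidly on every graph of maximum degree $\Delta$ when $(1-\beta)(\Delta+Cq)\le q$, for an absolute constant $C$. For even $q\ge4$, approximate counting is NP-hard when $(1-\beta)\Delta>q$. For each such $q$, this locates the computational threshold up to an additive constant in the degree. At zero temperature, we prove the conjectured polynomial mixing for proper colorings with $q\ge\Delta+2$ on all graphs of girth at least five and large, possibly unbounded, degree.

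## 1 Introduction

A **pairwise spin system** on a set $V$ of $n$ sites is a distribution on $[q]^V$, $q\ge2$, of the form
$$\mu(\sigma)\propto\exp\Big(\sum_v h_v(\sigma_v)+\sum_{\{u,v\}}H_{uv}(\sigma_u,\sigma_v)\Big),\qquad H_{vu}=H_{uv}^{\top},\quad H_{uu}=0.$$
Write $\eta_{uv}=\max_{a,b}|H_{uv}(a,b)|$, and set
$$\eta=\max_{u,v}\eta_{uv},\qquad K=\max_u\sum_v\eta_{uv}.$$
On graphs of large degree $\Delta$, phase transitions of many models occur when $K$ is a constant and $\eta$ has order $1/\Delta$.

A **pinning** of $\mu$ is its conditional law given the spins on a proper subset of $V$. The **Glauber dynamics** resamples a uniformly random site given all the others. We write its spectral gap as $\gamma(\mu)/n$. Its mixing time is then $O\big(n\log(1/\min\mu)/\gamma(\mu)\big)$. Throughout, $C$ and $c$ are positive absolute constants that may change from line to line.

### 1.1 Dobrushin's Condition

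Dobrushin's condition [Dob70] gives rapid mixing when the total worst-case influence on each site is below one. Leake and Oveis Gharan [LO25] replaced total variation influence by the pairwise spectral influence $\mathcal I(u,v)$. This is the largest maximal correlation of $\sigma_u$ and $\sigma_v$ over pinnings of all other sites. They showed that $\lambda_{\max}(\mathcal I)\le1-\epsilon$ implies spectral independence. Chen and Liu [CL26b] showed that it implies $\gamma(\mu)\ge\epsilon$; see also [LL26].

These conditions pay for pinnings that the dynamics leaves almost at once. The cone inequalities of [LiO26] recover part of this loss for colorings. The star inequalities of [CL26a] give a much stronger criterion, but require girth at least five, and that paper identifies 4-cycles as the obstruction. Our aim is a condition that holds on every graph and loses nothing asymptotically.

### 1.2 Main Results

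A **profile** $m=(m_v)_{v\in V}$ assigns a distribution on $[q]$ to each site. It is **$\delta$-self-consistent on $U\subseteq V$** if for every $u\in U$ there is $\xi_u\in[-\delta,\delta]^q$ with
$$m_u\propto\exp\Big(h_u+\sum_vH_{uv}m_v+\xi_u\Big).$$
The sites outside $U$ act as a boundary condition.

Consider vectors $y=(y_u)$ with $y_u\in\mathbb R^q$ and $\sum_am_u(a)y_u(a)=0$. Put $|y_u|^2=\sum_am_u(a)y_u(a)^2$ and $|y|^2=\sum_u|y_u|^2$. The **influence form** at $m$ is
$$Q_m(y)=\sum_{u\ne v}\sum_{a,b}m_u(a)m_v(b)H_{uv}(a,b)\,y_u(a)y_v(b),$$
where the outer sum is over ordered pairs. Let $\lambda_U(m)$ be the maximum of $Q_m(y)$ over unit vectors $y$ supported on $U$. Define
$$\Lambda_\delta=\sup\{\lambda_U(m):U\ne\varnothing,\ m\text{ is $\delta$-self-consistent on }U\}\ \ge0 .$$

**Theorem 1.1 (Main).** *For every pairwise spin system and every $\delta\in(0,1]$,*
$$\gamma(\mu)\ \ge\ 1-\Lambda_\delta-C(1+K)^2\sqrt{q\eta}/\delta .$$
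*The same bound holds for every pinning of $\mu$.*

The error does not depend on $n$ or on the graph. The mean-field free energy need not be convex, since profiles far from its critical points play no role.

The term $1-\Lambda_\delta$ cannot be improved. The **$N$-fold blow-up** of a system has $N$ copies of each site, with interaction $H_{uv}/N$ between each copy of $u$ and each copy of $v$. It keeps $K$ and divides $\eta$ by $N$.

**Theorem 1.2 (Sharpness).** *Let $m$ be $\delta$-self-consistent on $U$, where $\delta\ge0$, and replace $h_u$ by $h_u+\xi_u$ for $u\in U$. For every $\epsilon>0$ and all large $N$, the $N$-fold blow-up has a pinning with $\gamma\le\max\{1-\lambda_U(m),0\}+\epsilon$.*

Now fix a symmetric $q\times q$ matrix $H$ and a field $h$. Consider the systems $H_{uv}=A_{uv}H$, $h_v=h$, where $A$ is any weighted graph with nonnegative weights and weighted degrees at most one. Set $\Lambda(H,h)=\lim_{\delta\downarrow0}\sup_A\Lambda_\delta$. Let $\gamma(\delta,\epsilon)$ be the infimum of $\gamma$ over all such $A$ with weights at most $\epsilon$, all fields with $\|h_v-h\|_\infty\le\delta$, and all pinnings.

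**Corollary 1.3.** $\displaystyle\lim_{\delta\downarrow0}\lim_{\epsilon\downarrow0}\gamma(\delta,\epsilon)=\max\{1-\Lambda(H,h),0\}.$

### 1.3 Applications

**The antiferromagnetic Potts model.** For a graph of maximum degree at most $\Delta$ and $\beta\in(0,1)$, this model gives $\sigma$ weight $\beta^{\#\text{monochromatic edges}}$. For large $\Delta$, its uniqueness threshold on the regular tree is $(1-\beta)\Delta=q$; see [BBBR23] and the references there. Galanis, Štefankovič and Vigoda [GŠV15] proved that for even $q\ge4$ there is no FPRAS beyond this threshold unless $\mathsf{NP}=\mathsf{RP}$.

Dobrushin's condition gives rapid mixing for roughly $2(1-\beta)\Delta<q$ [SS97]. Chen and Liu [CL26a] reach $(1+\epsilon)(1-\beta)\Delta\le q$ for large $\Delta$ and girth at least five. As far as we know, all earlier results for general graphs and fixed $q\ge3$ lose a constant factor.

**Theorem 1.4.** *For every graph of maximum degree at most $\Delta$, every $q\ge2$, every $\beta\in(0,1)$ and every pinning,*
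$$\gamma\ \ge\ 1-\sqrt{(1-\beta)\Delta/q}-C(1-\beta).$$
*In particular, for an absolute constant $C'$, the condition $(1-\beta)(\Delta+C'q)\le q$ gives $\gamma\ge\frac14\big(1-(1-\beta)\Delta/q\big)$.*

We record three consequences.

- The mixing time is polynomial in $n$, even when $\Delta$ grows with $n$, and self-reducibility gives an FPRAS. For even $q\ge4$, only $O(q)$ values of $\Delta$ remain unclassified for each $\beta$.
- A gap for all pinnings implies spectral independence [AJKPV24]. By [CLV21], the mixing time is therefore $O(n\log n)$ for fixed $\Delta,q,\beta$.
- For every $q$, odd or even, the leading term of the threshold is sharp for a uniform gap. Apply Theorem 1.2 to one edge with $H=-\theta I$. The uniform profile is self-consistent and has eigenvalue $\theta/q$.

**Proper colorings.** Theorem 1.4 says nothing at $\beta=0$, where $\mu$ is uniform on proper colorings. Here polynomial mixing is conjectured for all $q\ge\Delta+2$ [Jer95].

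For general graphs of large degree, [LiO26] and [Yan26] reach about $1.74\Delta$ and $(1+1/e)\Delta$ colors. With $(1+\epsilon)\Delta$ colors and large $\Delta$, girth seven [JMV26] and girth five [CL26a] suffice. Rapid mixing with $\Delta+3$ colors holds when the girth is large in terms of $\Delta$ [CLMM23], and with $\Delta+5$ colors on line graphs [Haq26]. We obtain the conjectured number of colors at girth five.

**Theorem 1.5.** *There is $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$ and $q\ge\Delta+2$. On every graph of girth at least five and maximum degree at most $\Delta$, the uniform proper $q$-coloring satisfies $\gamma\ge1/(20\Delta)$. Hence the mixing time is $O(\Delta n^2\log q)$.*

The bound $\Delta+2$ is optimal, since graphs of arbitrarily large girth can have frozen $(\Delta+1)$-colorings [BBP18]. We do not prove the conjecture for graphs with triangles or 4-cycles, or for small $\Delta$.

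### 1.4 Technical Overview

We use the Bochner method [BCDP06], which recent work has developed as a form of trickle-down [GJMPPS26, CL26a, Haq26, BLO26, LiO26, Yan26]. The proof of Theorem 1.1 has three steps.

1. We expand the square of the generator. This leaves the influence form at the profile of conditional laws of the current configuration. It also leaves a positive term, the Dirichlet energy of the gradient of the test function.
2. We show that this energy forces the gradient to live where the profile is self-consistent. This is a weighted form of Chatterjee's exchangeable-pair argument for mean-field equations [Cha07].
3. At those sites we bound the influence form by $\Lambda_\delta$.

Step 2 is what removes the girth assumption. It uses the energy once per site, instead of sharing it among overlapping stars. The picture is that of semiclassical analysis, where low-energy states of a Witten Laplacian concentrate at critical points.

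For the Potts model, the bound at self-consistent profiles comes from Cauchy–Schwarz and $xe^{-x}\le1/e$, as in the tree contraction of [CLMM23]. For colorings we organize the terms by stars, following [CL26a], and compute all contributions of relative order $1/\Delta$. The deciding one is a gain at each vertex, which arises because the gradient must have mean zero on a randomly varying set of available colors.

## 2 Preliminaries

### 2.1 The Bochner Identity

Norms and inner products are those of $L^2(\mu)$, and $\|\cdot\|_*$ denotes the norm under whichever conditioning is in force. For $I\subseteq V$, let $P_I$ be conditional expectation given the spins outside $I$. Put
$$D_v=1-P_v,\qquad\mathcal L=\sum_vD_v,\qquad\mathcal E_I(\psi)=\sum_{v\in I}\|D_v\psi\|^2.$$
Fix a function $f$, and write
$$g_v=D_vf,\qquad E=\sum_v\|g_v\|^2=\langle f,\mathcal Lf\rangle,\qquad S=\sum_v\mathcal E_{V\setminus v}(g_v).$$
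Then
$$\|\mathcal Lf\|^2=E+\sum_{u\ne v}\langle g_u,g_v\rangle .\tag{1}$$
For an irreducible chain, if $\|\mathcal Lf\|^2\ge\gamma_0E$ for all $f$, then $\gamma(\mu)\ge\gamma_0$. This follows by taking $f$ to be an eigenfunction. If $u$ and $v$ do not interact, then $D_u$ and $D_v$ commute, and $\langle g_u,g_v\rangle=\|D_vg_u\|^2$.

### 2.2 Links of Codimension Two

**Lemma 2.1.** *Condition on all sites except $u,v$, and suppose $\sigma_u,\sigma_v$ have maximal correlation at most $\tau$. Let $f_0$ be the part of $f$ orthogonal to all functions $\alpha(\sigma_u)+\alpha'(\sigma_v)$. In the conditional space,*
$$\langle g_u,g_v\rangle=\langle D_vg_u,D_ug_v\rangle-\langle P_vg_u,P_ug_v\rangle,\tag{2}$$
$$\langle D_vg_u,D_ug_v\rangle\ge\|f_0\|^2-\tau^3\|g_u\|\|g_v\|,\qquad\|D_vg_u\|^2\le\|f_0\|^2+\tau^2\|g_u\|^2,\tag{3}$$
*and $\langle g_u,g_v\rangle\ge-\tau\|g_u\|\|g_v\|$.*

*Proof.* For (2), expand $\langle g_u-D_vg_u,\,g_v-D_ug_v\rangle$ and use $\langle D_vg_u,g_v\rangle=\langle g_u,D_ug_v\rangle=\langle g_u,g_v\rangle$.

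Both $D_u$ and $D_v$ fix $f_0$ and preserve the space of additive functions. An additive function in the range of $D_v$ equals $D_v\alpha$ for some mean-zero $\alpha(\sigma_v)$. Let $T=P_uP_vP_u$, which lies between $0$ and $\tau^2$ on such functions. Then
$$\|D_v\alpha\|^2=\langle\alpha,(1-T)\alpha\rangle,\qquad\|D_uD_v\alpha\|^2=\|D_uP_v\alpha\|^2=\langle\alpha,T(1-T)\alpha\rangle .$$
So on additive functions, $D_u$ contracts the range of $D_v$ by $\tau$, and vice versa. With $f_1=f-f_0$,
$$\langle D_vg_u,D_ug_v\rangle=\|f_0\|^2+\langle D_uf_1,D_uD_vD_uD_vf_1\rangle .$$
This gives the first bound in (3). The other two bounds follow in the same way from a single contraction. ∎

## 3 Local to Global Argument via Self-Consistent Profiles

Let $p_u=p_u^\sigma$ be the conditional law of the spin at $u$ given the rest of $\sigma$. Let $y_u(a)$ be the value of $g_u$ after the spin at $u$ is set to $a$. Then $y_u$ has mean zero under $p_u$, and with respect to the profile $p$ we have $|y_u|^2=P_u(g_u^2)$. In particular $\mathbb E|y|^2=E$.

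### 3.1 Reduction to the Influence Form

Let $\kappa_{uv}\le\eta_{uv}$ be the largest value, over $\sigma,a,b$, of $\sum_{b'}p_v(b')|H_{uv}(a,b')|$ and $\sum_{a'}p_u(a')|H_{uv}(a',b)|$. Put $\bar\kappa=\max_u\sum_v\kappa_{uv}\le K$.

**Lemma 3.1.** *If $\eta\le1$, then*
$$\|\mathcal Lf\|^2\ge(1-C\eta\bar\kappa)E+\tfrac12S-\mathbb E\,Q_p(y).$$

*Proof.* Fix $u\ne v$, condition on all other sites, and abbreviate $H=H_{uv}$ and $\kappa=\kappa_{uv}$. The joint law is $r(a)r'(b)e^{H(a,b)}/z$ for probability vectors $r,r'$, with $z=1+O(\eta)$. All conditional and marginal laws of the two spins are within a factor $1+O(\eta)$ of $r$ and $r'$. By the Schur test, the bilinear form with kernel $rr'|H|$ has norm $O(\kappa)$ in any of these measures.

Let $\alpha(\sigma_u)$ and $\alpha'(\sigma_v)$ have mean zero. Then $\sum r\alpha=-\sum rr'(e^H-1)\alpha=O(\kappa\|\alpha\|)$, and similarly for $\alpha'$. Writing $e^H=1+H+O(\eta|H|)$ gives
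$$\langle\alpha,\alpha'\rangle=\sum_{a,b}r(a)r'(b)H(a,b)\alpha(a)\alpha'(b)+O(\eta\kappa\|\alpha\|\|\alpha'\|).\tag{4}$$
In particular, Lemma 2.1 applies with $\tau=O(\kappa)$.

Take $\alpha=P_vg_u$ and $\alpha'=P_ug_v$, and let $\Phi_{uv}$ be the $(u,v)$ term of $Q_p(y)$. Since $g_u=\alpha+D_vg_u$ and $g_v=\alpha'+D_ug_v$, the Schur test and (4) give
$$|\mathbb E\Phi_{uv}-\langle\alpha,\alpha'\rangle|\le C\kappa\big(\eta\|g_u\|\|g_v\|+\|D_vg_u\|\|g_v\|+\|g_u\|\|D_ug_v\|\big).$$
Insert this and (3) into (2), and apply AM–GM with $\kappa^2\le\eta\kappa$. We obtain
$$\langle g_u,g_v\rangle\ge\tfrac12\|D_vg_u\|^2-\mathbb E\Phi_{uv}-C\eta\kappa\big(\|g_u\|^2+\|g_v\|^2\big).$$
Average over the conditioning and sum in (1). ∎

### 3.2 The Gradient Lives on Self-Consistent Sites

Define
$$\xi_u(a)=\sum_v\Big(H_{uv}(a,\sigma_v)-\sum_bH_{uv}(a,b)p_v(b)\Big).$$
Then $p_u\propto\exp(h_u+\sum_vH_{uv}p_v+\xi_u)$. So $p$ is $\delta$-self-consistent on the random set $U=\{u:\|\xi_u\|_\infty\le\delta\}$.

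**Lemma 3.2.** *If $\eta\le1$, then for all $u$ and $a$,*
$$\mathbb E\big[|y_u|^2\xi_u(a)^2\big]\le C(1+K)^2\eta\,\big(\|g_u\|^2+\mathcal E_{V\setminus u}(g_u)\big).$$

*Proof.* Write $g=g_u$ and $\xi=\xi_u(a)=\sum_{v\ne u}D_v\varphi_v$, where $\varphi_v=H_{uv}(a,\sigma_v)$. Changing one spin changes each $p_w$ by a factor $1+O(\eta)$. Hence it changes $\xi$ by at most $C(1+K)\eta$.

Let primes denote values after resampling the spin at $v$. Then
$$X:=\|g\xi\|^2=\sum_{v\ne u}\langle D_v\varphi_v,g^2\xi\rangle=\frac12\sum_{v\ne u}\mathbb E\big[(\varphi_v-\varphi_v')(g^2\xi-g'^2\xi')\big].$$
We have $|\varphi_v-\varphi_v'|\le2\eta_{uv}$ and
$$g^2\xi-g'^2\xi'=(g-g')(g\xi+g'\xi')+gg'(\xi-\xi').$$
By Cauchy–Schwarz and $\sum_v\eta_{uv}^2\le K\eta$,
$$X\le C\sqrt{K\eta\,\mathcal E_{V\setminus u}(g)\,X}+CK(1+K)\eta\|g\|^2 .$$
This bounds $X$ by the right side of the lemma. Finally, $|y_u|^2=P_u(g^2)$, and resampling $u$ changes $\xi$ by at most $C(1+K)\eta$. So $\mathbb E[|y_u|^2\xi^2]\le2X+C(1+K)^2\eta^2\|g\|^2$. ∎

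### 3.3 Proof of Theorem 1.1

A pinning is again a pairwise system, and pinning does not increase $\eta$, $K$ or $\Lambda_\delta$. So it suffices to treat $\mu$. We may assume that the claimed bound is positive.

Split $y=y^U+y^B$ according to whether a site lies in $U$. By Lemma 3.2 and a union bound over $a$,
$$\mathbb E|y^B|^2\le\epsilon_1^2(E+S),\qquad\epsilon_1=C(1+K)\sqrt{q\eta}/\delta .$$
The form $Q_p$ has norm at most $K$. Hence $Q_p(y)\le\Lambda_\delta|y|^2+2K|y^B||y|$, and
$$\mathbb E\,Q_p(y)\le\Lambda_\delta E+K\epsilon_1(2E+S).$$
If the constant in the theorem is large enough, then $\eta\le1$ and $K\epsilon_1\le1/2$. Lemma 3.1 now gives $\|\mathcal Lf\|^2\ge(1-\Lambda_\delta-CK\eta-2K\epsilon_1)E$, which proves the theorem. ∎

### 3.4 Sharpness

*Proof of Theorem 1.2.* Let $\lambda=\lambda_U(m)$, and fix $\alpha\in(0,1]$ with $\alpha\lambda<1$. Leave $M=\lfloor\alpha N\rfloor$ copies of each $u\in U$ free. Pin all other copies so that, for each $v$, the spin counts among its pinned copies are within $O(1)$ of being proportional to $m_v$.

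Write the count of spin $a$ among the free copies of $u$ as $m_u(a)\big(M+\sqrt M\,y_u(a)\big)$. Let $\nu$ be the product measure under which each free copy of $u$ has law $m_u$. Self-consistency cancels the terms linear in $y$. The pinned measure therefore has density proportional to
$$\exp\Big(\tfrac M{2N}Q_m(y)+O(|y|/\sqrt N)\Big)$$
with respect to $\nu$. Under $\nu$, the vector $y$ converges to a standard Gaussian for the norm $|\cdot|$.

Take $f=\psi(y)$ with $\psi$ smooth and compactly supported. On bounded sets of $y$, the conditional law of each free copy of $u$ tends uniformly to $m_u$. A Taylor expansion then shows that the sum of the single-site conditional variances of $f$ tends uniformly to $|\nabla\psi|^2$. Consequently,
$$\frac{\langle f,\mathcal Lf\rangle}{\|f\|^2}\longrightarrow\frac{\int|\nabla\psi|^2\,dG}{\int\psi^2\,dG},\qquad dG\propto e^{-\frac12|y|^2+\frac\alpha2Q_m(y)}\,dy .$$
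The Gaussian $G$ has variance $1/(1-\alpha\lambda)$ in the top eigendirection of $Q_m$. Apply the min–max principle to the span of smooth truncations of $1$ and of this coordinate. It gives $\limsup_N\gamma\le1-\alpha\lambda$. Take $\alpha=1$ if $\lambda<1$, and $\alpha$ slightly below $1/\lambda$ otherwise. ∎

*Proof of Corollary 1.3.* After a field perturbation of size $\delta$, every $\delta$-self-consistent profile is $2\delta$-self-consistent for the original fields. So Theorem 1.1 gives the lower bound. The family is closed under blow-ups, so Theorem 1.2 gives the upper bound. ∎

## 4 The Antiferromagnetic Potts Model

For this model we can replace Lemma 3.2 by a linear inequality. This improves the error from order $\sqrt\eta$ to order $\eta$.

*Proof of Theorem 1.4.* Put $J=\log(1/\beta)$ and $t=J\Delta/q$, so that $H_{uv}=-JI$ on edges. We may assume the claimed bound is positive. Since $J=(1-\beta)+O((1-\beta)^2)$, a large $C$ then gives $J\le1/100$ and $t\le1$. It suffices to prove $\gamma\ge1-\sqrt t-CJ$.

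For a free vertex $u$ and a color $a$, define
$$x=x_u(a)=J\,|\{v\sim u:\sigma_v=a\}|,\qquad\bar x=J\sum_{v\sim u,\ v\text{ free}}p_v(a).$$
The count in $x$ includes pinned neighbors. As $\sum_ax_u(a)\le tq$, Jensen's inequality gives
$$p_u(a)=\frac{e^{-x}}{\sum_be^{-x_u(b)}}\le\frac{e^{1-x}}q .$$
In particular $\bar\kappa\le e$.

Apply AM–GM to the numbers $\sqrt{p_u(a)}\,y_u(a)$ along each edge, and then Cauchy–Schwarz over the neighbors of $u$. This gives
$$Q_p(y)\le\sum_{u,a}p_u(a)y_u(a)^2\sqrt{J\Delta\,p_u(a)\,\bar x}\le\sqrt t\sum_{u,a}p_u(a)y_u(a)^2\,\frac{1+\bar xe^{1-x}}2 .\tag{5}$$
Let $\psi=g_u\mathbf 1[\sigma_u=a]$. Changing $\sigma_u$ leaves $x$ fixed and changes $\bar x$ by a factor at most $e^{2J}$. Therefore
$$\mathbb E\big[p_u(a)y_u(a)^2\,\bar xe^{1-x}\big]\le e^{2J}\,\mathbb E\big[\psi^2\,\bar xe^{1-x}\big].\tag{6}$$

We now replace $\bar x$ by $x$. Fix a free neighbor $v$, and condition on all other sites. Let $\psi_a$ be the value of $\psi$ when $\sigma_v=a$, and let $\pi=p_v(a)$. Cauchy–Schwarz gives $\pi(\psi_a-P_v\psi)^2\le(1-\pi)\|D_v\psi\|_*^2$. Hence $\pi\|\psi-\psi_a\|_*^2\le\|D_v\psi\|_*^2$, and for every $\epsilon>0$,
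$$\pi\|\psi\|_*^2\le(1+\epsilon)\,\pi\psi_a^2+(1+1/\epsilon)\|D_v\psi\|_*^2 .$$
Multiply by $Je^{1-x'}$, where $x'=x-J\mathbf 1[\sigma_v=a]$ does not depend on $\sigma_v$. Averaging and summing over $v$ gives
$$\mathbb E\big[\psi^2\bar xe^{1-x}\big]\le(1+\epsilon)e^J\,\mathbb E\big[\psi^2xe^{1-x}\big]+eJ(1+1/\epsilon)\,\mathcal E_{V\setminus u}(\psi).$$

Take $\epsilon=10J$ and use $xe^{1-x}\le1$. Summed over $u$ and $a$, the quantities $\|\psi\|^2$ add up to $E$, and the quantities $\mathcal E_{V\setminus u}(\psi)$ add up to $S$. So (5) and (6) give
$$\mathbb E\,Q_p(y)\le(\sqrt t+CJ)E+\tfrac12S .$$
Lemma 3.1 finishes the proof. The last assertion of the theorem follows from $1-\sqrt s\ge(1-s)/2$, with $C'=4C$. ∎

## 5 Proper Colorings at Girth Five

Here $\mu$ is uniform on proper colorings. The chain is irreducible for $q\ge\Delta+2$ [Jer95]. We assume $q\le3\Delta$ until the end of the section, and let $\Delta$ be large.

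We write $X\lesssim Y$ for $X\le C(\log\Delta)^CY$, and $N[v]=N(v)\cup\{v\}$. For $I\subseteq V$, let $a(I)$ be the number of colors absent from $I$. If $I$ is an independent set, its colors are conditionally independent and uniform on lists of size at least two. In that case $\|\psi-P_I\psi\|^2\le\mathcal E_I(\psi)$.

### 5.1 Available Colors

**Lemma 5.1.** *Give at most $\Delta$ vertices independent uniform colors from lists of sizes $n_i\ge2$. Let $B$ be the set of unused colors. Then:*

1. $\mathbb E|B|\ge q\exp\big(-\frac1q\sum_in_i\log\frac{n_i}{n_i-1}\big)\ge\Delta/4$.
2. $\mathbb P\big(\big||B|-\mathbb E|B|\big|\ge r\big)\le2e^{-2r^2/\Delta}$.
3. $\operatorname{Var}\sum_{b\in B}\phi(b)\le2\sum_b\mathbb P(b\in B)\phi(b)^2$ *for every $\phi$.*

*Proof.* The first claim is AM–GM over the colors, and the second is McDiarmid's inequality. The events $b\in B$ are pairwise negatively correlated. The third claim follows by splitting $\phi$ into its positive and negative parts. ∎

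**Lemma 5.2.** *Let $I$ be a subset of a neighborhood, and let $F=\{a(I)\le\Delta/5\}$. Given the colors outside $I$, the event $F$ has probability at most $e^{-c\Delta}$, and*
$$\|\psi\mathbf 1_F\|^2\lesssim\Delta^{-1}\mathcal E_I(\psi)+e^{-c\Delta}\|\psi\|^2 .\tag{7}$$
*Moreover, for an edge $uv$,*
$$\|\psi\mathbf 1[a(N(u)\setminus v)<\Delta/2.72]\|^2\lesssim\mathcal E_{V\setminus v}(\psi)+e^{-c\Delta}\|\psi\|^2 .\tag{8}$$

*Proof.* The probability bound follows from Lemma 5.1. A product of uniform measures on at most $q$ points satisfies $\operatorname{Ent}(\psi^2)\le C\log q\cdot\mathcal E_I(\psi)$ [DS96]. Combine this with the entropy inequality $\mathbb E[\psi^2Y]\le\operatorname{Ent}(\psi^2)+\mathbb E[\psi^2]\log\mathbb Ee^Y$, for $Y=c\Delta\mathbf 1_F/2$. This proves (7) for any event of conditional probability at most $e^{-c\Delta}$.

For (8), let $I=N(u)\setminus v$, and let $F'$ be the event that $a(N(z))\le\Delta/5$ for some $z\in I$. Sum (7) over $z$. Since $v\notin N(z)$, this bounds $\|\psi\mathbf 1_{F'}\|^2$ as required. The event $F'$ is determined outside $I$. Off $F'$, Lemma 5.1 gives $a(I)$ conditional mean at least $\Delta/e-O(1)$. As $e<2.72$, the remaining event has exponentially small conditional probability, and (7) applies. ∎

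Fix $v$ and condition on the colors outside $N[v]$. For $u\sim v$, let $A_u$ be the set of colors absent from $N(u)\setminus v$, and let $n_u=|A_u|\ge3$. In this section $p_u$ denotes the uniform law on $A_u$, and $\nu=\bigotimes_up_u$. Let $B_u$ and $B_v$ be the sets of colors absent from $N(v)\setminus u$ and from $N(v)$. Define
$$\omega(b)=\prod_{u\sim v}(1-p_u(b)),\quad\omega_u=\frac{\omega}{1-p_u},\quad Z=\sum_b\omega(b),\quad Z_u(b)=\sum_{b'\ne b}\omega_u(b').$$
The colors on $N(v)$ have density $|B_v|/Z\le12$ with respect to $\nu$. The laws of $\sigma_v$ and $\sigma_u$ are $\omega/Z$ and $p_uZ_u/Z$.

**Lemma 5.3.** *For $I=N(v)\setminus u$, we have $\|P_IP_v-P_{I\cup v}\|\le C/\sqrt\Delta$ and $\|\psi-P_{I\cup v}\psi\|^2\le8\,\mathcal E_{I\cup v}(\psi)$.*

*Proof.* Condition outside $I\cup v$, and let $\phi(\sigma_v)$ have mean zero. Put $Y=\sum_{b\in B_v}\phi(b)$, so that $P_v\phi=Y/|B_v|$. Under $\bigotimes_{z\in I}p_z$, the sum $Y$ has mean zero. By Lemma 5.1(3), its variance is at most $2\|\phi\|_*^2$ times the mean of $|B_v|$. So the event $a(I)>\Delta/5$ contributes at most $C\|\phi\|_*^2/\Delta$ to $\|P_v\phi\|_*^2$. Its complement contributes at most $e^{-c\Delta}\|\phi\|_*^2$, by Jensen's inequality and Lemma 5.2. This proves the first claim.

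If $P_{I\cup v}\psi=0$, then $\|\psi\|\le\|D_v\psi\|+\|\psi-P_I\psi\|+\|P_vP_I\psi\|$. The last term is at most $\|\psi\|/2$, which gives the second claim. ∎

### 5.2 The Inequality on an Edge

Fix an ordered edge $(v,u)$. Abbreviate $A=A_u$ and $B=B_u$, and put
$$W=P_{N(v)\setminus u},\quad\Pi=P_{N[v]\setminus u},\quad W'=P_{N(u)\setminus v},\quad\Pi'=P_{N[u]\setminus v}.$$
If $\zeta$ does not depend on $\sigma_u$, write $\zeta(b)$ for its value when $\sigma_v=b$. Define
$$\Gamma\zeta=\frac{\zeta(\sigma_u)\,\mathbf 1[\sigma_u\in B]}{|B|-1},\qquad\tau=\frac1{\sqrt{(|A|-1)(|B|-1)}}.$$
The function $\Gamma\zeta$ does not depend on $\sigma_v$. With $m$ the average of $\zeta$ over $B$, direct counting gives
$$P_v\zeta=m-\Gamma(\zeta-m),\qquad\|\Gamma\zeta\|_*\le\tau\|\zeta\|_*,\qquad\Pi\Gamma\zeta=\frac{(W\zeta)(\sigma_u)\,\omega_u(\sigma_u)}{Z_u(\sigma_u)} .\tag{9}$$
The norms here are conditional on all sites but $u,v$. The first two relations show that $\tau$ bounds the maximal correlation in Lemma 2.1.

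Set $\phi_v=P_{N(v)}g_v$, and
$$\Psi_u=\Pi\Gamma\phi_v,\qquad\bar\Psi_u=P_{N[v]}\Psi_u=\frac1Z\sum_bp_u(b)\omega_u(b)\phi_v(b),$$
$$R_{v,u}=\tfrac\Delta2\|\Psi_u\|^2+\tfrac12\|\Gamma\phi_v-\Psi_u\|^2-\|\bar\Psi_u\|^2 .$$
We measure errors against
$$\rho=\sum_{(i,j)\in\{(u,v),(v,u)\}}\Big(\mathcal E_{N[j]\setminus i}(g_i)+\Delta^{-1}\mathcal E_{V\setminus i}(g_i)+\Delta^{-2}\|g_i\|^2\Big).$$
By the girth assumption, the sum of $\rho$ over ordered edges is at most $4S+2E/\Delta$. Call a term **negligible** if its absolute value is $\lesssim\rho/\sqrt\Delta$.

**Lemma 5.4.** *Up to a negligible term,*
$$\langle g_u,g_v\rangle\ge10^{-4}\|D_vg_u\|^2-\frac{0.004}{\Delta^2}\|g_u\|^2-\frac12\mathcal E_{N(v)\setminus u}(g_u)-\frac{\|\phi_u\|^2}{2\Delta}-R_{v,u}.$$

*Proof.* Write $h=P_ug_v$, $\phi=\phi_v=Wh$, $\Psi=\Psi_u$ and $\bar\Psi=\bar\Psi_u$. Let $F_A=\{|A|\le\Delta/5\}$ and $F_B=\{|B|\le\Delta/5\}$. By the definition of $\rho$ and Lemmas 5.2 and 5.3,
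$$\begin{gathered}\|g_u\|,\|g_v\|\le\Delta\sqrt\rho,\qquad\|(1-W')g_u\|,\|h-\phi\|\le\sqrt{\Delta\rho},\\ \|(1-\Pi)g_u\|,\|(1-\Pi')g_v\|\le\sqrt{8\rho},\\ \|\mathbf 1_{F_A}g_u\|,\|\mathbf 1_{F_B}g_v\|\lesssim\sqrt\rho,\qquad\|\mathbf 1_{F_B}g_u\|,\|\mathbf 1_{F_A}g_v\|\lesssim\sqrt{\rho/\Delta}.\end{gathered}\tag{10}$$
The last two bounds on $g_v$ also hold for $h$ and $\phi$. This follows from Jensen's inequality, except for $\|\mathbf 1_{F_B}\phi\|$, which is at most $e^{-c\Delta}\|\phi\|$.

We have $\tau\le6/\Delta$ if neither of $F_A,F_B$ occurs, and $\tau\le2/\sqrt\Delta$ if at most one occurs. Hence
$$\|\Gamma\phi\|\lesssim\sqrt\rho,\qquad\|\Gamma(h-\phi)\|\lesssim\sqrt{\rho/\Delta}.\tag{11}$$
Also, $\|\mathbf 1_Fg_u\|\|\mathbf 1_Fg_v\|$ is negligible for $F=F_A$ and for $F=F_B$.

Let $m$ be the average of $h$ over $B$. Since $g_u\perp m$, equations (2) and (9) give
$$\langle g_u,g_v\rangle=\langle D_vg_u,D_ug_v\rangle-\langle g_u,\Gamma m\rangle+\langle g_u,\Gamma(h-\phi)\rangle+\langle g_u,\Gamma\phi-\Psi\rangle+\langle g_u,\Psi\rangle .$$
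We bound the five terms in order.

*First term.* In (3), the term with $\tau^3$ averages to a negligible quantity. Also $\|\tau g_u\|^2\le36\|g_u\|^2/\Delta^2$ up to a negligible term. Keeping a $10^{-4}$ fraction of $\|f_0\|^2$ gives the first two terms of the lemma.

*Second term.* Condition outside $\{u,v\}$. As $h$ has mean zero, $|A||B|m=\sum_{b\in A\cap B}h(b)$. Every $\zeta(\sigma_v)$ satisfies $\sum_{b\in B}|\zeta(b)|\le2|B|\|\zeta\|_*$. So $|m|\le\|g_v\|_*$, and the contribution of $F_A\cup F_B$ is negligible. Off this event,
$$|m|\le\frac C\Delta\|h-\phi\|_*+\frac C{\Delta^2}|Y|,\qquad Y=\sum_{b\in A\cap B}\phi(b).$$
Now condition only outside $N[v]$. Under $\nu$, the sum $Y$ has mean $|A|Z\bar\Psi$ and variance at most $3Z\|\phi\|_*^2$. So $\|Y\|\le C\Delta^2\|\bar\Psi\|+C\sqrt\Delta\,\|\phi\|$. By (9) and (10), the second term is at most $C\sqrt\rho\,\|\bar\Psi\|$ in absolute value, up to a negligible term.

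*Third term.* By (9), $\Pi\Gamma(h-\phi)=0$. So we may replace $g_u$ by $(1-\Pi)g_u$, and the term is negligible by (10) and (11).

*Fourth term.* Since $P_v\Gamma\phi=\Gamma\phi$,
$$\langle Wg_u,\Gamma\phi-\Psi\rangle=\langle(1-\Pi)g_u,(WP_v-\Pi)\Gamma\phi\rangle .$$
This is negligible by Lemma 5.3, (10) and (11). The part involving $(1-W)g_u$ is at least $-\frac12\mathcal E_{N(v)\setminus u}(g_u)-\frac12\|\Gamma\phi-\Psi\|^2$.

*Fifth term.* There are no edges between $N(v)\setminus u$ and $N[u]\setminus v$, so $W$ and $\Pi'$ commute. Put $\phi'=W\Pi'g_v$. Then $\phi-\phi'=P_uW(1-\Pi')g_v$ has norm at most $\sqrt{8\rho}$.

By (9) and the girth assumption, $\Psi'=\Pi\Gamma\phi'$ does not depend on the colors of $N(u)\setminus v$. Both $\|\mathbf 1_{F_B}(\phi-\phi')\|$ and $\|\mathbf 1_{F_A}\phi'\|$ are at most $2e^{-c\Delta}\|g_v\|$. Using $\tau\le6/\Delta+2\Delta^{-1/2}\mathbf 1_{F_A}+\mathbf 1_{F_B}$, we get
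$$\|\Psi-\Psi'\|\le\|\tau(\phi-\phi')\|\lesssim\sqrt\rho/\Delta .$$
Thus $\langle(1-W')g_u,\Psi\rangle=\langle(1-W')g_u,\Psi-\Psi'\rangle$ is negligible.

Next, $g_u\perp\bar\Psi$, so $|\langle W'g_u,\bar\Psi\rangle|\le\sqrt{\Delta\rho}\,\|\bar\Psi\|$. Apply AM–GM to $\langle W'g_u,\Psi-\Delta^{-1/2}\bar\Psi\rangle$. This gives
$$\langle W'g_u,\Psi\rangle\ge-\frac{\|W'g_u\|^2}{2\Delta}-\frac\Delta2\|\Psi\|^2+\Big(\sqrt\Delta-\frac12\Big)\|\bar\Psi\|^2-\sqrt\rho\,\|\bar\Psi\| .$$
Here $\|W'g_u\|^2\le\|\phi_u\|^2+\|D_vg_u\|^2\le\|\phi_u\|^2+\rho$.

Finally, $C\sqrt\rho\,\|\bar\Psi\|\le\frac12\sqrt\Delta\,\|\bar\Psi\|^2+C\rho/\sqrt\Delta$. This absorbs the two remaining terms of that form and leaves at least $\|\bar\Psi\|^2$. ∎

### 5.3 The Inequality on a Star

**Lemma 5.5.** *For every $v$,*
$$\sum_{u\sim v}R_{v,u}\le\Big(\frac12-\frac{0.1}\Delta\Big)\|\phi_v\|^2+\|P_v\phi_v\|^2+\mathrm{err}_v,$$
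*where $\mathrm{err}_v\lesssim\Delta^{-1}\mathcal E_{V\setminus v}(g_v)+e^{-c\Delta}\|g_v\|^2$.*

*Proof.* Condition outside $N[v]$, and write $\phi=\phi_v$. For a function $F$ of the color, put $[F]=Z^{-1}\sum_b\omega(b)\phi(b)^2F(b)$, so that $[1]=\|\phi\|_*^2$. Let $x(b)=\sum_up_u(b)$. By (9),
$$\Delta\sum_u\|\Psi_u\|_*^2=[M],\qquad M=\Delta\sum_u\frac{p_u\,\omega}{(1-p_u)^2Z_u},$$
$$\|\Gamma\phi\|_*^2=\Big[\frac{p_u}{1-p_u}\,\mathbb E_\nu\Big(\frac1{|B_u|-1}\,\Big|\,b\in B_u\Big)\Big].\tag{12}$$

*Small lists.* We always have $\omega\le e^{-x}$ and $Z_u\ge\Delta/4-1$. By Lemma 5.1, the expectation in (12) is $O(1/\Delta)$. So the conditional value of $\sum_uR_{v,u}$ is always at most $C[1]$. The sets $N(u)\setminus v$ are disjoint. By (7) and Jensen's inequality, the event that some $n_u\le\Delta/5$ therefore contributes only to $\mathrm{err}_v$.

From now on, assume all $n_u>\Delta/5$. Then
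$$x\le5,\qquad\omega=e^{-x}+O(1/\Delta),\qquad Z_u=Z+O(1),\qquad Z\ge\Delta/e-O(1).$$
Outside an event of $\nu$-probability $2e^{-\sqrt\Delta}$, the sizes $|B_u|$ and $|B_v|$ are $(1+o(1))Z$. So (12) gives
$$\sum_u\|\Gamma\phi-\Psi_u\|_*^2=\sum_u\big(\|\Gamma\phi\|_*^2-\|\Psi_u\|_*^2\big)=\Big[\frac{x(1-\omega)}Z+o(1/\Delta)\Big].\tag{13}$$

*The gain.* Let $Y=\sum_{b\in B_v}\phi(b)$. It has $\nu$-mean zero, and $\mathbb E_\nu Y^2\le2Z[1]$. Hence
$$\|P_v\phi\|_*^2=Z^{-1}\mathbb E_\nu\big(Y^2/|B_v|\big)\ge Z^{-2}\operatorname{Var}_\nu Y-o(1/\Delta)[1].$$
Put $r_u=p_u/(1-p_u)$. For $b\ne b'$,
$$\nu(b,b'\in B_v)=\omega(b)\omega(b')\prod_u\big(1-r_u(b)r_u(b')\big).$$
The product equals $1-\sum_ur_u(b)r_u(b')+O(\Delta^{-2})$. Since $\sum_br_u(b)\omega(b)\phi(b)=Z\bar\Psi_u$, expanding the variance gives
$$\|P_v\phi\|_*^2+\sum_u\bar\Psi_u^2\ge\Big[\frac{1-\omega}Z-o(1/\Delta)\Big].\tag{14}$$

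*The balance.* By (13) and (14), it remains to bound from below, for each color,
$$T=\frac{1-M}2+\frac{(1-\omega)(1-x/2)}Z .$$
We have $M=\Delta xe^{-x}/Z+O(1/\Delta)$. If $|x-1|\ge\Delta^{-1/4}$ or $Z\ge(1+\Delta^{-1/4})\Delta/e$, then $T\ge c\Delta^{-1/2}$.

Otherwise $x=1+o(1)$, $\omega=1/e+o(1)$ and $Z=(1+o(1))\Delta/e$. Put $s_1=\Delta\sum_up_u(b)^2$ and $s_2=\sum_u1/n_u$. From $\omega\le e^{-x-s_1/(2\Delta)}$ and $xe^{-x}\le1/e$,
$$\sum_u\frac{p_u\omega}{(1-p_u)^2}\le\frac1e\Big(1+\frac{3s_1/2+o(1)}\Delta\Big).$$
Apply Lemma 5.1(1) to the at most $\Delta-1$ neighbors of $v$ other than $u$:
$$Z_u+\omega_u\ge q\exp\Big(-\frac{\Delta-1+s_2/2+o(1)}q\Big).$$
The right side increases with $q$. Substituting $q=\Delta+2$ gives
$$Z_u\ge\frac\Delta e\Big(1+\frac{4-s_2/2-o(1)}\Delta\Big).$$
Combining these estimates,
$$\Delta T\ge2-\tfrac34s_1-\tfrac14s_2+\tfrac{e-1}2-o(1).$$

Let $k$ be the number of neighbors with $n_u<\Delta/2.72$. Then $s_1\le2.72x+25k/\Delta$ and $s_2\le2.72+5k/\Delta$. Since $2-2.72+(e-1)/2>0.139$, in all cases
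$$\Delta T\ge0.13-20k/\Delta .$$
After averaging, the term involving $k$ is $20\Delta^{-2}\sum_u\|\phi\,\mathbf 1[n_u<\Delta/2.72]\|^2$. By Jensen's inequality and (8), it belongs to $\mathrm{err}_v$. ∎

### 5.4 Proof of Theorem 1.5

Insert Lemmas 5.4 and 5.5 into (1). Each nonadjacent pair has at most one common neighbor. So the terms $\frac12\mathcal E_{N(v)\setminus u}(g_u)$ use at most half of the contribution $\|D_zg_u\|^2$ of each nonadjacent pair $(u,z)$. All errors sum to $o(S+E/\Delta)$. Therefore
$$\|\mathcal Lf\|^2\ge\sum_v\Big(\|g_v\|^2-\Big(1-\frac{0.1}\Delta\Big)\|\phi_v\|^2-\|P_v\phi_v\|^2\Big)+10^{-4}S-\frac{0.004}\Delta E-o\Big(S+\frac E\Delta\Big).$$
Because $P_vg_v=0$,
$$\|g_v\|^2=\|\phi_v\|^2+\|g_v-\phi_v\|^2\ge\|\phi_v\|^2+\|P_v\phi_v\|^2 .$$
Also $\sum_v\|\phi_v\|^2\ge E-S$. Hence $\|\mathcal Lf\|^2\ge E/(20\Delta)$ for large $\Delta$.

If $q>3\Delta$, then $\tau\le1/(q-\Delta)<1/(2\Delta)$ on every edge. The last bound of Lemma 2.1 and (1) then give $\gamma\ge1/2$. ∎

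## 6 Future Directions

Theorem 1.4 stops $O(q)$ short of the threshold degree. Closing this window seems to require an inequality that is exact on trees, which ours is not.

Theorem 1.1 needs weak interactions, so it does not cover hard constraints. For colorings we substituted a girth assumption. A version of Lemma 3.2 for hard constraints in the presence of short cycles would be a step toward the conjecture on all graphs.
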